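\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Dilation bounds for the density of states and applications to the random displacement model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate how the integrated density of states of the random displacement model changes when the lattice is dilated. From this we deduce, in every dimension, that it is locally H\"older continuous of every order below $1/2$. This holds at all energies for repulsive single-site potentials. For arbitrary bounded, compactly supported potentials it holds at high energies, and above any given positive energy if the lattice is dilute. For arbitrary non-overlapping potentials we also prove continuity at all energies, with modulus $\log\log(1/\eps)/\log(1/\eps)$. The displacements are only required to have a compactly supported density of bounded variation.
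\end{abstract}

\section{Introduction}
For an ergodic Schr\"odinger operator on $L^2(\R^d)$, the integrated density of states $N(E)$ is the limiting number of eigenvalues below $E$ per lattice cell. Upper bounds on
$$N(E+\eps)-N(E-\eps),$$
together with their finite volume versions, known as Wegner estimates, are a basic tool in the study of random operators. We consider these bounds for the random displacement model
\begin{equation}\label{model}
H_\omega=-\Delta+\sum_{n\in\Z^d}q\big(x-a(n+\omega_n)\big).
\end{equation}
Here $a>0$ is the lattice spacing, $q$ is the potential of one atom, and the displacements $\omega_n\in\R^d$ are independent and identically distributed.

Such bounds go back to Wegner \cite{W}. For alloy-type models with a single-site potential of fixed sign they are known at all energies \cite{CHK}, and the proof uses that the operator is monotone in each random variable. The operator (\ref{model}) has no such monotonicity, whatever the sign of $q$; see the survey \cite{KLNS2}. In dimension one, ODE methods are available \cite{BS}. For $d\geq2$, the results specific to (\ref{model}) concern low energies. Klopp \cite{K93} treated a semiclassical regime, and Ghribi and Klopp \cite{GK} treated small displacements in a periodic background. Klopp, Loss, Nakamura and Stolz \cite{KLNS} proved that $N$ is H\"older continuous near the bottom of the spectrum when $q$ is smooth and reflection symmetric and the atoms can reach the corners of their cells. At other energies, the best estimate known to us is that of Bourgain and Klein \cite{BK} for general bounded potentials. It gives the modulus $|\log\eps|^{-1/4}$ for $d=2$ and $|\log\eps|^{-1/8}$ for $d=3$, and does not cover $d\geq4$. Thus, to our knowledge, two questions were open away from the bottom of the spectrum: whether $N$ is H\"older continuous for $d\geq2$, and whether it is even continuous in high dimensions. The second is a case of the continuity problem in Simon's list \cite{S21}.

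Our main result, Theorem \ref{holder}, is the bound
$$N(E+\eps)-N(E-\eps)\leq C\eps^{1/2}\log^d(1/\eps)$$
in every dimension. It holds at all energies if $q$ is repulsive, and above an explicit threshold for every bounded $q$ with compact support. The threshold can be replaced by any positive energy when the atoms stay in their cells and $a$ is large. Theorem \ref{wegner} is a related finite volume estimate. Theorem \ref{logthm} answers the continuity question for all non-overlapping potentials, at all energies and in all dimensions. For $d=2,3$ it also improves the moduli just quoted.

The H\"older bound comes from moving all atoms at once. By a virial identity, dilating the configuration by $e^s$ lowers the eigenvalues by at least a multiple of $s$. In infinite volume, the dilated configuration has a law singular to the original one. In a box of side $L$, however, the law of each atom changes only by $O(sL)$ in total variation, and cutting space into such boxes affects a fraction $O(1/L)$ of the cells. Balancing these two errors gives the exponent $1/2$.

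Several ingredients are due to others. Proving a Wegner estimate with a vector field on the probability space is Klopp's method \cite{K93,K95}. Positivity of the virial for repulsive potentials is classical \cite{L}, and a repulsivity condition was used for randomly rescaled potentials in \cite{CHM}. The trace estimate for local perturbations is that of Hundertmark, Killip, Nakamura, Stollmann and Veseli\'c \cite{HKNSV}. Subharmonicity was applied to the density of states by Craig and Simon \cite{CS}, and to non-monotone models by Bourgain \cite{B}. We combine it with Thomas' argument \cite{T} for periodic operators.

Section \ref{prelim} fixes the notation. Section \ref{general} gives two general results: a stability estimate (Theorem \ref{stable}) and a criterion for H\"older continuity (Theorem \ref{criterion}). In Section \ref{appl} we state and prove the three theorems described above. The trace estimate is proved in the Appendix.

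\section{Preliminaries}\label{prelim}
Throughout the paper, $d\geq1$ and $q$ is a real, bounded, measurable function supported in the open ball $B_r$ of radius $r$ centered at $0$. The common law of the $\omega_n$ has a density $\rho\in BV(\R^d)$ with compact support $K$. Uniform distributions on balls and cubes are examples. Constants $C,c>0$ may depend on $d,q,\rho,a$ and on a bounded range of energies, but never on $L$, $\eps$ or $\omega$.

Put $\Lambda_L=(-L/2,L/2)^d$. For $b>0$, let $H(b,\omega,L)$ be the Dirichlet restriction to $b\Lambda_L$ of
$$-\Delta+\sum_{n\in\Z^d}q\big(x-b(n+\omega_n)\big).$$
Let $\cN(E;A)$ be the number of eigenvalues of $A$ in $(-\infty,E]$. For $a\leq b\leq ea$ the potentials are uniformly bounded, so comparison with the free Laplacian gives
\begin{equation}\label{weyl}
\cN(E;H(b,\omega,L))\leq CL^d.
\end{equation}
For $0\leq t\leq1$, let $N_{b,t}$ be the integrated density of states of the model with spacing $b$ and displacements $t\omega_n$. It is the right-continuous distribution function determined by
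\begin{equation}\label{ids}
\int F\,dN_{b,t}=\lim_{L\to\infty}L^{-d}\,\E\Tr F(H(b,t\omega,L))
\end{equation}
for continuous $F$ vanishing near $+\infty$; see \cite{PF}. The function of interest is $N=N_{a,1}$, while $N_{a,0}$ belongs to a periodic operator.

For $0<\eps\leq1/2$ we put
$$\ell_\eps=\log^d(1/\eps).$$
Let $F_{E,\eps}$ be the continuous function that equals $1$ on $(-\infty,E]$, vanishes on $[E+\eps,\infty)$ and is affine in between. A \emph{local modification} of a Dirichlet Schr\"odinger operator is a change of its domain and potential inside one ball of bounded radius, with all potentials uniformly bounded below. By Lemma A in the Appendix,
\begin{equation}\label{local}
\text{one local modification changes }\Tr F_{E,\eps}(H)\text{ by at most }C\ell_\eps.
\end{equation}

Since $\rho\in BV$, the distributions $\nabla\rho$ and $\dv(x\rho)$ are finite measures. Up to sign, they are the derivatives of $\rho$ along translations and along mass-preserving dilations. Both flows are isometries of $L^1$. Hence the density $\rho_{t,v}$ of $t\omega_0+v$ satisfies
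\begin{equation}\label{tv}
\|\rho_{t,v}-\rho\|_1\leq C\big(|v|+|\log t|\big),\qquad t>0,\ v\in\R^d.
\end{equation}
If $\rho\in W^{1,1}$, its score is $\nabla\rho/\rho$ and its Fisher information is $I(\rho)=\int_{\rho>0}|\nabla\rho|^2/\rho$.

\section{General bounds for the density of states}\label{general}
We begin with two consequences of (\ref{local}). In both, $F=F_{E,\eps}$.

\begin{lemma}\label{compare}
(i) For $a\leq b\leq ea$ and every odd integer $L\geq1$,
$$\Big|L^{-d}\,\E\Tr F(H(b,\omega,L))-\int F\,dN_{b,1}\Big|\leq\frac{C\ell_\eps}{L}.$$
(ii) Let $U\subset\R^d$ be bounded and open and let $S\subset\Z^d$ be finite. Write $A(\xi)$ for the Dirichlet restriction to $U$ of $-\Delta+\sum_{n\in S}q(x-a(n+\xi_n))$. If the $\xi_n$ are independent, have densities $\rho_n$ and satisfy $|\xi_n|\leq R$, then
$$\big|\E\Tr F(A(\xi))-\E\Tr F(A(\omega))\big|\leq C\ell_\eps\sum_{n\in S}\|\rho_n-\rho\|_1,$$
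where $C$ depends on $R$ but not on $U$ or $S$.
\end{lemma}
\begin{proof}
(i) For odd $k$, the cube $b\Lambda_{kL}$ is tiled by $k^d$ lattice translates of $b\Lambda_L$. The walls between them consist of at most $dk^dL^{d-1}$ closed faces of cells of side $b$. Remove these faces from the domain one at a time. Each removal is a local modification. The final operator is a direct sum of $k^d$ operators, each of which has, up to translation, the law of $H(b,\omega,L)$. Therefore
$$\big|\E\Tr F(H(b,\omega,kL))-k^d\,\E\Tr F(H(b,\omega,L))\big|\leq Ck^dL^{d-1}\ell_\eps.$$
Divide by $(kL)^d$ and let $k\to\infty$.

(ii) Couple $\xi_n$ and $\omega_n$, independently for different $n$, so that they differ with probability $\frac12\|\rho_n-\rho\|_1$. We pass from $A(\xi)$ to $A(\omega)$ by one local modification for each site where they differ. All intermediate potentials are uniformly bounded, because all displacements are bounded. Now use (\ref{local}) and take expectations.
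\end{proof}

The next estimate holds for every $q$ and at every energy. The smoothing scale $\eps$ enters it only through a logarithm.

\begin{theorem}\label{stable}
For $E$ in a bounded set and $0<\eps\leq1/2$,
\begin{align}
\Big|\int F_{E,\eps}\,dN_{e^sa,1}-\int F_{E,\eps}\,dN\Big|&\leq C\sqrt s\,\ell_\eps,&&0<s\leq1,\label{stab1}\\
\Big|\int F_{E,\eps}\,dN_{a,t}-\int F_{E,\eps}\,dN\Big|&\leq C(1-t)\,\ell_\eps,&&\tfrac12\leq t\leq1.\label{stab2}
\end{align}
\end{theorem}
\begin{proof}
Put $C_0=r/a+\max_{y\in K}|y|$ and $S=\{n\in\Z^d:|n|_\infty\leq L/2+C_0\}$. For $b\geq a$ and $0\leq t\leq1$, only the sites in $S$ contribute to $H(b,t\omega,L)$. Thus (\ref{stab2}) follows from Lemma \ref{compare}(ii) with $\xi_n=t\omega_n$, together with (\ref{tv}) and (\ref{ids}).

For (\ref{stab1}), choose an odd integer $L$ with $s^{-1/2}\leq L\leq s^{-1/2}+2$, so that $sL\leq3$. The atoms of $H(e^sa,\omega,L)$ are located at $a(n+\xi_n)$, where
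\begin{equation}\label{xi}
\xi_n=e^s\omega_n+(e^s-1)n.
\end{equation}
For $n\in S$ we have $|\xi_n|\leq C$. By (\ref{tv}), the density $\rho_n$ of $\xi_n$ satisfies $\|\rho_n-\rho\|_1\leq CsL$.

The frame $e^sa\Lambda_L\setminus a\Lambda_L$ has bounded thickness, so it can be removed from the domain by $CL^{d-1}$ local modifications. What remains is the operator $A(\xi)$ of Lemma \ref{compare}(ii) with $U=a\Lambda_L$. Since $A(\omega)=H(a,\omega,L)$, we get
$$\big|\E\Tr F_{E,\eps}(H(e^sa,\omega,L))-\E\Tr F_{E,\eps}(H(a,\omega,L))\big|\leq C\ell_\eps\big(L^{d-1}+sL^{d+1}\big).$$
Apply Lemma \ref{compare}(i) with $b=a$ and with $b=e^sa$. The left side of (\ref{stab1}) is then at most $C\ell_\eps(1/L+sL)\leq C\ell_\eps\sqrt s$.
\end{proof}

We next compute how the eigenvalues move under dilation. Our operators are real, so we work with real eigenfunctions, extended by zero to $\R^d$. For $\varphi\in W^{1,1}_{\rm loc}(\R^d)$ put
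$$\nu(\varphi)=\int q(x)\dv\big(x\varphi(x)\big)\,dx.$$
Thus $\nu$ is the distribution $-x\cdot\nabla q$, and
\begin{equation}\label{nubound}
|\nu(\varphi)|\leq\|q\|_\infty\int_{B_r}\big(d|\varphi|+r|\nabla\varphi|\big)\,dx.
\end{equation}
The function $h\mapsto\int q(e^hx)\varphi(x)\,dx=\int q(x)e^{-dh}\varphi(e^{-h}x)\,dx$ is continuously differentiable, with
\begin{equation}\label{nuder}
\frac{d}{dh}\Big|_{h=0}\int q(e^hx)\varphi(x)\,dx=-\nu(\varphi).
\end{equation}
With $y_n=b(n+\omega_n)$, define the \emph{virial} of $\psi\in H^1_0(b\Lambda_L)$ by
\begin{equation}\label{virial}
\cV(\psi)=2\|\nabla\psi\|_2^2+\sum_{n\in\Z^d}\nu\big(\psi^2(y_n+\cdot)\big).
\end{equation}
Let $J$ be a compact interval and $0<\kappa\leq1$. We say that \emph{condition $V(J,\kappa)$ holds at side length $L$} if the following is true for all $b\in[a,ea]$ and all $\omega\in K^{\Z^d}$: every normalized eigenfunction $\psi$ of $H(b,\omega,L)$ whose eigenvalue is at distance less than $\kappa$ from $J$ satisfies $\cV(\psi)\geq\kappa$.

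\begin{lemma}\label{flow}
Suppose that $V(J,\kappa)$ holds at side length $L$. Let $E\in J$, $0<\delta\leq\kappa/2$ and $s=2\delta/\kappa$. Then, for every $\omega\in K^{\Z^d}$,
$$\cN(E+\delta;H(a,\omega,L))\leq\cN(E-\delta;H(e^sa,\omega,L)).$$
\end{lemma}
\begin{proof}
Let $\lambda_j(\sigma)$ be the $j$th eigenvalue of $H(e^\sigma a,\omega,L)$. Fix $\sigma\in[0,1]$ and put $b=e^\sigma a$. By scaling, $H(e^hb,\omega,L)$ is unitarily equivalent to the operator with quadratic form
$$\mathcal E_h(\psi)=e^{-2h}\|\nabla\psi\|_2^2+\sum_n\int q\big(e^h(x-y_n)\big)\psi(x)^2\,dx,\qquad\psi\in H_0^1(b\Lambda_L).$$
The change of variables preceding (\ref{nuder}) gives $|\mathcal E_h(\psi)-\mathcal E_0(\psi)|\leq C|h|\,\|\psi\|_{H^1}^2$ for $|h|\leq1$. By the min-max principle, $\lambda_j$ is continuous.

Let $W$ be the span of the first $j$ eigenfunctions at $h=0$. Then $\lambda_j(\sigma+h)$ is at most the largest eigenvalue of the matrix $\mathcal E_h|_W$, with equality at $h=0$. By (\ref{nuder}), this matrix has derivative $-\cV|_W$ at $h=0$. The right derivative of its largest eigenvalue is the maximum of $-\cV$ over the unit vectors of its top eigenspace. These vectors are eigenfunctions with eigenvalue $\lambda_j(\sigma)$. Hence the upper right Dini derivative satisfies
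\begin{equation}\label{dini}
D^+\lambda_j(\sigma)\leq-\kappa\quad\text{whenever }\operatorname{dist}(\lambda_j(\sigma),J)<\kappa.
\end{equation}

Suppose that $\lambda_j(0)\leq E+\delta$, and put $g(\sigma)=\lambda_j(\sigma)-(E+\delta-\kappa\sigma)$. If $g(s)>0$, let $\sigma_0$ be the last zero of $g$ in $[0,s]$. Then $|\lambda_j(\sigma_0)-E|\leq\delta<\kappa$. By continuity and (\ref{dini}), $g$ is nonincreasing just to the right of $\sigma_0$, which is a contradiction. So $g(s)\leq0$, that is, $\lambda_j(s)\leq E-\delta$.
\end{proof}

\begin{theorem}\label{criterion}
If $V(J,\kappa)$ holds at every odd side length, then
\begin{equation}\label{main}
N(E+\eps)-N(E-\eps)\leq C\eps^{1/2}\log^d(1/\eps),\qquad E\in J,\ 0<\eps\leq1/2.
\end{equation}
\end{theorem}
\begin{proof}
Since $N$ is locally bounded, we may assume $\eps\leq\kappa/4$. Lemma \ref{flow}, with $\delta=2\eps$ and $s=4\eps/\kappa$, gives
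$$\Tr F_{E+\eps,\eps}(H(a,\omega,L))\leq\Tr F_{E-2\eps,\eps}(H(e^sa,\omega,L)).$$
Take expectations, divide by $L^d$ and let $L\to\infty$. Using (\ref{stab1}), we find
\begin{align*}
N(E+\eps)\leq\int F_{E+\eps,\eps}\,dN&\leq\int F_{E-2\eps,\eps}\,dN_{e^sa,1}\\
&\leq\int F_{E-2\eps,\eps}\,dN+C\sqrt s\,\ell_\eps\leq N(E-\eps)+C\sqrt\eps\,\ell_\eps.\qedhere
\end{align*}
\end{proof}

\section{Regularity results for the random displacement model}\label{appl}
We now apply Section \ref{general} to concrete classes of potentials. Each of the following assumptions is used only where it is named.
\begin{itemize}
\item[$(A_1)$] The potential is repulsive: $q\geq0$, $\int q>0$, and $q(tx)\leq q(x)$ for all $x\in\R^d$ and $t\geq1$.
\item[$(A_2)$] The center of each atom stays in its open cell: $K\subset\Lambda_1$.
\item[$(A_3)$] The potential of each atom stays in its open cell: $aK+\supp q\subset a\Lambda_1$.
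\end{itemize}
Assumption $(A_1)$ covers radially decreasing bumps and positive multiples of indicator functions of star-shaped sets. Their strength is arbitrary and they may overlap.

Let $m$ be the largest number of the sets $n+K+B_{r/a}$, $n\in\Z^d$, that have a common point. Define
\begin{equation}\label{threshold}
v=m\|q\|_\infty,\qquad E_*=(d+1)v+r^2v^2.
\end{equation}

\begin{theorem}\label{holder}
The bound (\ref{main}) holds on a compact interval $J$ in each of the following cases:
\begin{itemize}
\item[(i)] $q$ satisfies $(A_1)$ and $J$ is arbitrary;
\item[(ii)] $q$ is arbitrary and $J\subset(E_*,\infty)$;
\item[(iii)] $q$ is arbitrary, $(A_2)$ holds, $J\subset[E_1,\infty)$ with $E_1>0$, and $a\geq a_0$, where $a_0$ depends only on $d,q,K$ and $E_1$.
\end{itemize}
In each case $N$ is H\"older continuous on $J$ of every order $\alpha<1/2$.
\end{theorem}

In finite volume we obtain a bound that is linear in $\eps$.

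\begin{theorem}\label{wegner}
Suppose that $I(\rho)<\infty$. In cases (i) and (ii) of Theorem \ref{holder}, for $E\in J$, $0<\eps\leq1/2$ and $L\geq1$,
$$\int_L^{L+1}\E\Tr\mathbf 1_{(E-\eps,E+\eps]}\big(H(a,\omega,l)\big)\,dl\leq C\big(1+\sqrt{I(\rho)}\,\big)\,\eps\,L^{1+3d/2},$$
where $C$ depends on $\rho$ only through $K$.
\end{theorem}

The last result restricts neither the energy nor the shape of the potential.

\begin{theorem}\label{logthm}
Suppose $(A_3)$. For every compact interval $J$,
$$N(E+\eps)-N(E-\eps)\leq C\,\frac{\log\log(1/\eps)}{\log(1/\eps)},\qquad E\in J,\ 0<\eps\leq1/10.$$
In particular, $N$ is continuous on $\R$ in every dimension.
\end{theorem}

\begin{rem}
(i) Some regularity of the displacements is necessary in Theorem \ref{holder}(i). For $d=1$ and symmetric Bernoulli displacements, $N$ can fail to be H\"older continuous even when $q$ is an even repulsive bump \cite{BLS}.

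(ii) The average over $l$ cannot be dropped from Theorem \ref{wegner} as stated, because case (ii) includes $q=0$.

(iii) We do not claim that the exponent $1/2$ is optimal. Near the bottom of the spectrum, and under the hypotheses of \cite{KLNS}, that paper gives every exponent below $1$. For a general $q$ outside the three cases of Theorem \ref{holder}, we do not prove H\"older continuity, and Theorem \ref{logthm} is the best bound we obtain.
\end{rem}

\subsection{Estimates for the virial}
In this subsection $b\in[a,ea]$, $\omega\in K^{\Z^d}$ and $y_n=b(n+\omega_n)$. The function $\psi$ is a normalized eigenfunction of $H(b,\omega,L)$ with eigenvalue $\lambda$.

\begin{proposition}\label{vrep}
Under $(A_1)$ there is $c>0$ such that $\cV(\psi)\geq c$ for all $L>0$ and all $\lambda$.
\end{proposition}
\begin{proof}
If $\varphi\geq0$, then $\int q(e^hx)\varphi(x)\,dx$ is nonincreasing in $h$. By (\ref{nuder}), $\nu$ is a positive functional. Also $\nu(1)=d\int q>0$.

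Choose $R\geq r$ so that the balls $y_n+B_R$ cover $\R^d$ for all $b$ and $\omega$. They have uniformly bounded overlap. For real $u\in H^1(\R^d)$, let $\bar u$ be its mean over $B_R$. Apply $\nu$ to the inequality $\bar u^2\leq2u^2+2(u-\bar u)^2$. By (\ref{nubound}) and the Poincar\'e inequality,
$$\nu(1)\,\bar u^2\leq2\nu(u^2)+C\|u-\bar u\|^2_{H^1(B_R)}\leq2\nu(u^2)+C\|\nabla u\|^2_{L^2(B_R)}.$$
A second use of the Poincar\'e inequality gives
$$\|u\|^2_{L^2(B_R)}\leq C\big(\nu(u^2)+\|\nabla u\|^2_{L^2(B_R)}\big).$$
Taking $u=\psi(y_n+\cdot)$ and summing over $n$, we obtain $1\leq C\cV(\psi)$.
\end{proof}

\begin{proposition}\label{vhigh}
For every $q$ and every $L>0$ we have $\cV(\psi)\geq\lambda-E_*$.
\end{proposition}
\begin{proof}
Since $b\geq a$, each point lies in at most $m$ of the balls $y_n+B_r$. The total potential is therefore bounded by $v$, and $T:=\|\nabla\psi\|_2^2\geq\lambda-v$. By (\ref{nubound}) and the Cauchy--Schwarz inequality, the sum in (\ref{virial}) has modulus at most $v(d+2r\sqrt T)$. Hence
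$$\cV(\psi)\geq2T-2rv\sqrt T-dv\geq T-r^2v^2-dv\geq\lambda-E_*.\qedhere$$
\end{proof}

\begin{proposition}\label{vdilute}
Suppose $(A_2)$ and let $J'\subset(0,\infty)$ be compact. There is $a_1=a_1(d,q,K,J')$ such that $\cV(\psi)\geq\lambda$ whenever $a\geq a_1$, $L$ is odd and $\lambda\in J'$.
\end{proposition}
\begin{proof}
We claim that for every $\eta>0$ there is $R>r$ such that
\begin{equation}\label{rellich}
\|u\|^2_{H^1(B_r)}\leq\eta\|u\|^2_{L^2(B_R)}
\end{equation}
whenever $u\in H^1(B_R)$ solves $(-\Delta+q)u=\mu u$ in $B_R$ with $\mu\in J'$. Otherwise there are solutions $u_k$ in $B_k$, with energies $\mu_k\in J'$, such that $\|u_k\|_{H^1(B_r)}=1$ and $\|u_k\|^2_{L^2(B_k)}\leq1/\eta$. By interior $H^2$ estimates, a subsequence converges in $H^1_{\rm loc}$. Its limit is a nonzero $L^2(\R^d)$ eigenfunction of $-\Delta+q$ with a positive eigenvalue. A bounded potential with compact support has no positive eigenvalues \cite[Section XIII.13]{RS}, so the claim follows.

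Let $a\geq R/\operatorname{dist}(K,\partial\Lambda_1)$. Each ball $y_n+B_R$ then lies in the cell $b(n+\Lambda_1)$. Since $L$ is odd, this cell is either contained in $b\Lambda_L$ or disjoint from it. By (\ref{rellich}), $\sum_n\|\psi\|^2_{H^1(y_n+B_r)}\leq\eta$. It follows that $\|\nabla\psi\|_2^2\geq\lambda-\eta\|q\|_\infty$. By (\ref{nubound}), $\cV(\psi)\geq2\lambda-C\eta$, where $C$ depends only on $d$ and $q$. Choose $\eta$ with $C\eta\leq\min J'$.
\end{proof}

\subsection{Proofs of Theorems \ref{holder} and \ref{wegner}}
\begin{proof}[Proof of Theorem \ref{holder}]
In cases (i) and (ii), Propositions \ref{vrep} and \ref{vhigh} give a $\kappa>0$ such that $V(J,\kappa)$ holds at every side length. So Theorem \ref{criterion} applies.

In case (iii) we may assume $E_1\leq1$. For $a\geq r/\operatorname{dist}(K,\partial\Lambda_1)$ we have $m=1$, so $E_*$ does not depend on $a$. By case (ii), it is enough to treat $J=[E_1,E_*+1]$. Apply Proposition \ref{vdilute} with $J'=[E_1/2,E_*+2]$. For large $a$ it shows that $V(J,E_1/2)$ holds at every odd side length, and Theorem \ref{criterion} applies again.
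\end{proof}

\begin{proof}[Proof of Theorem \ref{wegner}]
Condition $V(J,\kappa)$ holds at every side length, with a $\kappa$ that depends on $\rho$ only through $K$. By (\ref{weyl}) we may assume $\eps\leq\kappa/2$. Put $s=2\eps/\kappa$ and $S=\{n:|n|_\infty\leq3(L+1)/2+C_0\}$, with $C_0$ as in the proof of Theorem \ref{stable}.

For $l\leq3(L+1)$, let $g(l,\xi)$ be the number of eigenvalues in $(-\infty,E-\eps]$ of the Dirichlet operator on $a\Lambda_l$ with atoms at $a(n+\xi_n)$, $n\in S$. Put
$$G(l)=\E g(l,\omega)=\E\,\cN(E-\eps;H(a,\omega,l)).$$
Let $\xi$ be given by (\ref{xi}). For $l\leq L+1$, Lemma \ref{flow} says that
\begin{equation}\label{w1}
\cN(E+\eps;H(a,\omega,l))\leq g(e^sl,\xi).
\end{equation}
The joint density of $(\xi_n)_{n\in S}$ is
$$p_s(x)=\prod_{n\in S}e^{-ds}\rho\big(e^{-s}(n+x_n)-n\big).$$
Differentiating in $s$ and changing variables gives $\|\partial_sp_s\|_1=\E|Z|$, where
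$$Z=\sum_{n\in S}\Big(d+(n+\omega_n)\cdot\frac{\nabla\rho}{\rho}(\omega_n)\Big).$$
The summands are independent. They are centered, because $\int\dv((n+x)\rho(x))\,dx=0$, and each has variance at most $CL^2I(\rho)$. Thus
$$\|p_s-p_0\|_1\leq CsL^{1+d/2}\sqrt{I(\rho)}.$$
Since $0\leq g\leq CL^d$ on the supports of $p_0$ and $p_s$, it follows that
\begin{equation}\label{w2}
\E g(e^sl,\xi)\leq G(e^sl)+CsL^{1+3d/2}\sqrt{I(\rho)}.
\end{equation}
Finally, $0\leq G\leq CL^d$ implies
$$\int_L^{L+1}G(e^sl)\,dl\leq\int_L^{e^s(L+1)}G(l)\,dl\leq\int_L^{L+1}G(l)\,dl+CsL^{d+1}.$$
Together with (\ref{w1}) and (\ref{w2}), this proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{logthm}}
By (\ref{stab2}), a concentration of states near $E$ persists when the displacements $\omega$ are replaced by $t\omega$ with $t$ close to $1$. We continue analytically in $t$ to the periodic operator at $t=0$, where such a concentration can be ruled out.

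We may assume that $q$ is not zero almost everywhere. After translating $q$ and $K$ in opposite directions, we may also assume $0\in K$. Put $M=\|q\|_\infty+1$, $p=d+1$ and
$$\varphi_z(\lambda)=\log_+\frac1{|\lambda-z|}.$$
For an operator $A$ in the Schatten class $S_p$, with eigenvalues $\mu_j$, the regularized determinant is
$${\det}_p(1-A)=\prod_je_p(\mu_j),\qquad e_p(\mu)=(1-\mu)\exp\Big(\sum_{k=1}^{p-1}\frac{\mu^k}k\Big).$$
It is holomorphic in $A\in S_p$ and satisfies $\log|\det_p(1-A)|\leq C\|A\|_{S_p}^p$; see \cite[Chapter 9]{STI}. For $z$ in a bounded subset of $\mathbb C$ and $\lambda\geq1-M$ with $\lambda\neq z$,
\begin{equation}\label{factor}
\Big|\log\Big|e_p\Big(\frac{z+M}{\lambda+M}\Big)\Big|+\varphi_z(\lambda)\Big|\leq\frac C{(\lambda+M)^p}.
\end{equation}
Indeed, the logarithmic singularities at $\lambda=z$ cancel, and $\log|e_p(\mu)|=O(|\mu|^p)$ as $\mu\to0$.

\begin{proposition}\label{periodic}
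For every compact interval $J$, $\sup_{E\in J}\int\varphi_E\,dN_{a,0}<\infty$.
\end{proposition}
\begin{proof}
Let $V_0=\sum_nq(\cdot-an)$ and $H_k=(-i\nabla+k)^2+V_0$ on $\R^d/a\Z^d$. By Floquet theory, $\int\varphi_E\,dN_{a,0}$ is the average of $\Tr\varphi_E(H_k)$ over $k\in[0,2\pi/a]^d$. The function
$$D(k,E)={\det}_p\big(1-(E+M)(H_k+M)^{-1}\big)$$
is real analytic on $\R^d\times\R$ and vanishes exactly when $E$ is an eigenvalue of $H_k$. By (\ref{factor}), $\Tr\varphi_E(H_k)\leq C-\log|D(k,E)|$.

For no $E$ does $D(\cdot,E)$ vanish identically. This is Thomas' argument \cite{T}. For $k=(\pi/a+i\tau,0,\dots,0)$ with $\tau>0$, every eigenvalue of the normal operator $(-i\nabla+k)^2$ has imaginary part of modulus at least $2\pi\tau/a$. So $H_k-E$ is invertible for large $\tau$. By the analytic Fredholm theorem, it is invertible for some real $k$.

Fix $(k_0,E_0)$. After a rotation of the $k$ variables, $D(\cdot,E_0)$ is not identically zero on the line through $k_0$ in the first coordinate direction. By the Weierstrass preparation theorem, near $(k_0,E_0)$ the function $D$ is a nonvanishing function times a monic polynomial of fixed degree in that coordinate. The integral of $\log_+(1/|x-\zeta|)$ over $x\in\R$ is bounded uniformly in $\zeta\in\mathbb C$. Hence the integral of $\log_+(1/|D(k,E)|)$ over a neighborhood of $k_0$ is bounded for $E$ near $E_0$. Compactness finishes the proof.
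\end{proof}

\begin{proposition}\label{analytic}
Suppose $(A_3)$ and let $z$ range over a bounded subset of $\mathbb C\setminus\R$. There are a bounded, convex, open set $\Omega\subset\mathbb C$ containing $[0,1]$ and a constant $C$ with the following property. For every such $z$, every odd $L$ and every $\omega\in K^{\Z^d}$, there is a subharmonic function $u\leq0$ on a neighborhood of $\overline\Omega$ such that
\begin{equation}\label{sub}
-C\leq u(t)+L^{-d}\Tr\varphi_z(H(a,t\omega,L))\leq0,\qquad0\leq t\leq1.
\end{equation}
\end{proposition}
\begin{proof}
Since $q$ need not be smooth, we first move the dependence on $t$ into the coefficients. Let $Q$ be the smallest closed box with sides parallel to the axes that contains $\supp q$. By $(A_3)$, convexity and $0\in K$, the boxes $Q+tay$ with $y\in K$ and $t\in[0,1]$ lie in a fixed compact subset of $a\Lambda_1$.

For each face of the cell $a\Lambda_1$, take the affine function that vanishes on this face and equals $1$ on the corresponding face of $Q$. Let $\chi$ be the minimum of these $2d$ functions and the constant $1$. Then $\chi=1$ on $Q$ and $\chi=0$ on the boundary of the cell. On the cell $a(n+\Lambda_1)$ define
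$$\Phi_t(x)=x+ta\omega_n\,\chi(x-an).$$
Its Jacobian is $w_t=1+ta\omega_n\cdot\nabla\chi(x-an)$. On a region where $\chi$ equals one of the $2d$ affine functions, $w_t$ is the value of that function on the corresponding face of $Q+ta\omega_n$. Hence $c\leq w_t\leq C$ for $t\in[0,1]$. On each segment of the cell parallel to $\omega_n$, the map $\Phi_t$ is increasing and fixes the endpoints. It is therefore a piecewise affine, uniformly bi-Lipschitz homeomorphism of $a\Lambda_L$.

The map $\Phi_t$ translates $an+Q$ by $ta\omega_n$. So it pulls the potential of $H(a,t\omega,L)$ back to $V_0$, and $w_t=1$ almost everywhere on $\{V_0\neq0\}$. Put
$$B_t=w_t(D\Phi_t)^{-1}(D\Phi_t)^{-T},\qquad T_t=-\dv B_t\nabla+V_0+Mw_t.$$
The coefficients are rational in $t$, with denominators that are powers of $w_t$. They extend holomorphically to a complex neighborhood of $[0,1]$ that is independent of $L$ and $\omega$. After shrinking this neighborhood, they are bounded there and satisfy $\operatorname{Re}B_t\geq c$ and $\operatorname{Re}(V_0+Mw_t)\geq c$. Choose $\Omega$ with closure in this neighborhood.

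By the Lax--Milgram lemma, $R_t=T_t^{-1}w_t$ is a uniformly bounded holomorphic family of operators from $L^2(a\Lambda_L)$ to $H_0^1(a\Lambda_L)$. Let $\Delta_D$ be the Dirichlet Laplacian of $a\Lambda_L$. Viewed as an operator on $L^2$, $R_t$ is then holomorphic in $S_p$, and
$$\|R_t\|_{S_p}^p\leq C\Tr(1-\Delta_D)^{-p/2}\leq CL^d,$$
because $p>d$. Consequently
$$u_0(t)=L^{-d}\log\big|{\det}_p(1-(z+M)R_t)\big|$$
is subharmonic and bounded above by $C$.

For $t\in[0,1]$, composition with $\Phi_t$ shows that $R_t$ is similar to $(H(a,t\omega,L)+M)^{-1}$. Moreover, $\Tr(H(a,t\omega,L)+M)^{-p}\leq CL^d$. Summing (\ref{factor}) over the eigenvalues gives
$$\big|u_0(t)+L^{-d}\Tr\varphi_z(H(a,t\omega,L))\big|\leq C.$$
We obtain $u$ by subtracting a large constant from $u_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{logthm}]
We may assume that $\eps$ is small. Put
$$z=E+i\eps,\qquad\eta=\log^{-(d+1)}(1/\eps),\qquad\Gamma=[1-\eta,1].$$
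Let $\varpi$ be the harmonic measure of $\Omega\setminus\Gamma$ seen from $0$. Consider the Green potential in $\Omega$ of the uniform probability measure on $\Gamma$. It is harmonic off $\Gamma$, vanishes on $\partial\Omega$, is at most $C\log(1/\eta)$ on $\Gamma$, and is at least $c$ at $0$. Therefore
\begin{equation}\label{harm}
\varpi(\Gamma)\geq\frac c{\log(1/\eta)}.
\end{equation}

The function $u$ of Proposition \ref{analytic} is nonpositive on $\partial\Omega$, so $u(0)\leq\int_\Gamma u\,d\varpi$. Insert (\ref{sub}), take expectations and let $L\to\infty$. The function $\varphi_z$ is continuous with compact support. Thus (\ref{weyl}), (\ref{ids}) and dominated convergence give
\begin{equation}\label{two}
\int_\Gamma\Big(\int\varphi_z\,dN_{a,t}\Big)\varpi(dt)\leq C+\int\varphi_z\,dN_{a,0}\leq C.
\end{equation}
In the last step we used $\varphi_z\leq\varphi_E$ and Proposition \ref{periodic}.

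Let $\mu=N(E+\eps)-N(E-\eps)$ and $F=F_{E+\eps,\eps}-F_{E-2\eps,\eps}$. Then $0\leq F\leq1$, $F=1$ on $[E-\eps,E+\eps]$, and $\varphi_z\geq\log(1/(3\eps))$ on the support of $F$. For $t\in\Gamma$, estimate (\ref{stab2}) yields
$$\int\varphi_z\,dN_{a,t}\geq\log\frac1{3\eps}\int F\,dN_{a,t}\geq(\mu-C\eta\ell_\eps)\log\frac1{3\eps}\geq\mu\log\frac1{3\eps}-C.$$
Combining this with (\ref{harm}) and (\ref{two}), we conclude that
$$\mu\log\frac1{3\eps}\leq C\log\frac1\eta\leq C\log\log\frac1\eps.\qedhere$$
\end{proof}

\section*{Appendix. Traces under local modifications}
The estimate below and its proof follow \cite{HKNSV}. We give the argument because we need to change the domain as well as the potential.

\medskip
\noindent{\bf Lemma A.} {\it For $i=1,2$, let $H_i=-\Delta+V_i$ with Dirichlet conditions on a bounded open set $U_i\subset\R^d$, where $V_i$ is bounded and $V_i\geq-M$. Suppose that $U_1\setminus B=U_2\setminus B$ for a closed ball $B$ of radius $R$, and that $V_1=V_2$ on this set. Then, for $E\leq M$ and $0<\eps\leq1/2$,
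$$|\Tr F_{E,\eps}(H_1)-\Tr F_{E,\eps}(H_2)|\leq C\log^d(1/\eps),$$
where $C$ depends only on $d,M$ and $R$.}

\begin{proof}
Adding $M$ to the potentials and to $E$, we may assume $V_i\geq0$ and $E\leq2M$. For $T\geq1$, let $B'$ be the open ball of radius $R+T$ concentric with $B$. Put $P_i=e^{-H_i}$, and let $Q_i$ be the same semigroup operator for the domain $U_i\cap B'$. Extend all four operators by zero to $L^2(\R^d)$.

Let $X$ be Brownian motion with generator $\Delta$. By the Feynman--Kac formula,
$$(P_i-Q_i)f(x)=\E_x\big[\theta_i\,\mathbf 1_{\{X[0,1]\not\subset B'\}}f(X_1)\big],\qquad\theta_i=\mathbf 1_{\{X[0,1]\subset U_i\}}e^{-\int_0^1V_i(X_t)dt}.$$
We have $0\leq\theta_i\leq1$, and $\theta_1=\theta_2$ on paths that avoid $B$. A path that meets both $B$ and the complement of $B'$ has diameter at least $T$. This has probability at most $Ce^{-cT^2}$, uniformly in $x$. By the Cauchy--Schwarz inequality,
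$$|(P_1-P_2-Q_1+Q_2)f|^2\leq Ce^{-cT^2}e^{\Delta}|f|^2.$$
Integrating, we get $\|P_1-P_2-Q_1+Q_2\|\leq Ce^{-cT^2/2}$.

By comparison with the Dirichlet Laplacian of a cube containing $B'$, the $k$th singular value of $Q_i$ is at most $\exp(-ck^{2/d}/(R+T)^2)$. Hence
$$s_{2k-1}(P_1-P_2)\leq Ce^{-cT^2/2}+2\exp\big(-ck^{2/d}/(R+T)^2\big).$$
The choice $T=k^{1/(2d)}$ gives $s_k(P_1-P_2)\leq C\exp(-ck^{1/d})$, with new constants. By the spectral theorem, $P_1-P_2=G+G'$ with $G,G'$ self-adjoint and
$$\operatorname{rank}G\leq C\log^d(1/\eps),\qquad\|G'\|_{S_1}\leq\eps.$$

Define $\phi(x)=F_{E,\eps}(-\log x)$ for $x>0$ and $\phi(x)=0$ for $x\leq0$. This function is nondecreasing, takes values in $[0,1]$, vanishes near $0$, and has Lipschitz constant at most $C/\eps$. Also $\Tr F_{E,\eps}(H_i)=\Tr\phi(P_i)$. Interlacing of eigenvalues gives
$$|\Tr\phi(P_2+G)-\Tr\phi(P_2)|\leq\operatorname{rank}G.$$
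By Lidskii's inequality, the ordered positive eigenvalues of $P_1$ and $P_2+G$ differ by at most $\|G'\|_{S_1}$ in $\ell^1$. So $|\Tr\phi(P_1)-\Tr\phi(P_2+G)|\leq C$, and the lemma follows.
\end{proof}

\end{document}
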